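\documentclass[11pt]{article}

\usepackage{natbib}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\setlist[itemize]{leftmargin=*}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Lag}{\mathrm{Lag}}

\title{Testing Monotonicity of Distributions over Arbitrary Partial Orders\\ with Sublinearly Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the problem of deciding, from samples, whether a distribution over a known $n$-element partial order is monotone or far from monotone.
Testers with $o(n)$ samples were known for special orders, such as grids and matchings, and it was open whether every partial order admits one.
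We show that every partial order does: at any constant distance, $O(n (\log\log n)^2 / \log n)$ samples and polynomial time suffice.
This is within a factor $O((\log\log n)^2)$ of the known lower bound.
Following an idea from mechanism design with partial verification, we split the order constraints into layers, one for each value that a probability can take.
We then use collisions among the samples to replace each layer by a graph of low degree, whose edges can all be tested at once.
Finally, we obtain testers with $O(n (\log\log n)^4/\log n)$ samples for every property defined by monotone linear inequalities in two variables, such as Lipschitz conditions on an arbitrary graph.
\end{abstract}

\section{Introduction}

Distributions are often expected to respect an {\em order}.
Among equally priced products, one that has all the features of another should sell at least as often.
In a lottery for a single prize, an applicant who could pass for another should win at least as often, or he would misreport.
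In both examples there is a known partial order $\preceq$ on a set of $n$ elements, and we expect the distribution $p$ to be {\em monotone}: $p(u) \le p(v)$ whenever $u \preceq v$.
To check this from samples, we need a {\em tester}.
A tester must accept if $p$ is monotone and reject if $p$ is at total variation distance at least $\varepsilon$ from every monotone distribution, in each case with probability at least $2/3$.

One can always learn $p$ from $O(n/\varepsilon^2)$ samples and then solve a linear program.
A tester that uses $o(n)$ samples must do something else, since it never sees most of the elements.
On total orders and grids of fixed dimension, monotone distributions are simple enough to be learned from few samples, and this leads to much better testers \citep{bkr04,adk15}.
General orders have no such structure.
Already on a {\em matching}, which consists of $n/2$ disjoint comparable pairs, learning a monotone distribution takes $\Omega(n)$ samples.

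What can be done on such orders?
\citet{bfrv11} initiated the study of general partial orders and proved a lower bound of $n^{1-o(1)}$.
\citet{agpry19} showed that, for a sufficiently small constant $\varepsilon$, matchings require $\Omega(n/\log n)$ samples and that $O(n/\log n)$ suffice.
Their tester extends to bipartite orders of bounded degree, at a cost polynomial in the degree.
They also gave several tools aimed at the general case, but left it open.
To our knowledge, the best upper bound valid for all partial orders has remained the learning bound.

Our question is therefore: can monotonicity be tested with $o(n)$ samples on every partial order?
The difficulty is that there may be $\Theta(n^2)$ comparable pairs, and a distribution far from monotone may violate only a vanishing fraction of them.

\subsection{Our Results and Techniques}

\paragraph{A sublinear tester for every partial order.}
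Our main result (Theorem~\ref{thm:main}) answers the question affirmatively, with a polynomial-time tester that uses
\[
    O\left(\frac{n (\log\log n)^2}{\log n} \cdot \frac{\log^2(2/\varepsilon)}{\varepsilon^5}\right)
\]
samples.
Together with the lower bound for matchings, this shows that the worst-case sample complexity is $n/(\log n)^{1-o(1)}$ for every sufficiently small constant $\varepsilon$.
We do not determine whether the factor $(\log\log n)^2$ is necessary, and we have not optimized the dependence on $\varepsilon$.

\paragraph{From order constraints to layers.}
We start from an idea of \citet{zcc21}.
They observe that when all types have the same preferences, a mechanism is truthful exactly when it is monotone along the misreporting relation.
They represent such a mechanism in a layered graph with one vertex for each type and outcome, where truthfulness says that the chosen set is closed in every layer.
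We use this representation with probabilities in place of outcomes.
If the violated edges of each layer can be covered by few vertices, then the layers can be repaired separately and stacked into a nearby monotone distribution (Lemma~\ref{lem:layers}).
So in each layer we only need to look for edges from {\em high} vertices to {\em low} vertices.

\paragraph{From general graphs to low-degree graphs.}
Our main technical step (Lemma~\ref{lem:sparsify}) removes almost all edges of a layer.
Take a vertex $v$ and many of its predecessors.
If a noticeable fraction of them are high, then $v$ should not be low, and this single condition replaces all edges into $v$.
Otherwise, we can discard these predecessors and lose only a few high vertices.

It matters that we ask about predecessors.
Detecting {\em low} vertices in a set is expensive, because it amounts to estimating how many elements are unseen.
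Detecting {\em high} vertices is cheap, because they produce more multiway collisions.
At a constant threshold, polylogarithmically many predecessors are enough, and this becomes the degree of the remaining graph.

\paragraph{Testing low-degree graphs.}
When the degree is $D$, we add up an estimate of the violation over all remaining edges.
The bias on each edge must be well below $1/D$.
We construct estimators with this accuracy (Lemma~\ref{lem:soft}) at the price of a factor $\log^2 D$ in the number of samples, which is the source of the factor $(\log\log n)^2$.

\paragraph{Generalizing to two-variable constraints.}
\citet{zcc21} remark that costly misreporting can be modeled by edges between different layers.
In Section~\ref{sec:general}, we use such edges to test any system of inequalities $a\,p(u) - b\,p(v) \le c$ with $a, b \ge 0$, again with $n/(\log n)^{1-o(1)}$ samples at constant distance (Theorem~\ref{thm:general}).

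\subsection{Further Related Work}

Besides the orders mentioned above, sublinear testers are known for orders of small width \citep{bfrv11} and for the Boolean cube \citep{rv20}.
These results exploit the shape of the order, while ours makes no assumption about it.

Another line of work tests monotonicity of {\em functions}, whose values can be queried.
There, the connection to vertex covers of violated pairs appears in \citet{flnrrs02}, and the decomposition of $\ell_1$ distance over thresholds in \citet{bry14}.
Lemma~\ref{lem:layers} is a variant of these facts.
Layered closure constructions also have a long history in optimization \citep{picard76,hn94,ishikawa03}.
Our setting differs in that the value at a typical element cannot be observed even approximately.

Our degree reduction is modeled on the graph container algorithm of \citet{kw82}, which \citet{bs23} applied to graph property testing.
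That algorithm asks whether single vertices belong to a hidden set.
Ours only asks approximate questions about large groups, and does so in few rounds.

Finally, logarithmic savings through polynomial approximation are well known for symmetric properties such as entropy and support size \citep{vv11,jvhw15,wy19}.
Laguerre polynomials and Bessel functions appear in that literature as well \citep{vv11,osw16}.
Lemma~\ref{lem:soft} belongs to this family, in a form suited to very small bias.

\section{Monotonicity over a Partial Order}
\label{sec:monotone}

Let $\preceq$ be a partial order on a set $V$ of $n \ge 16$ elements, let $p$ be the unknown distribution, and let $\varepsilon \in (0,1)$.
We first describe the ingredients of the tester and then assemble them.
All proofs for this section are in Appendix~\ref{app:monotone}.

\paragraph{Notation.}
We rescale the probabilities as $\lambda_u = n\,p(u)$, so that $\sum_u \lambda_u = n$.
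Let
\[
    L = \ln n, \qquad \ell = \ln\ln n, \qquad T = L^4, \qquad \delta = \varepsilon/20, \qquad \theta_j = \delta(1+\delta)^j \quad (j \ge 0).
\]
If $n$ is below an absolute constant or $\varepsilon < L^{-1/3}$, then the learning bound $O(n/\varepsilon^2)$ is within all the bounds we claim.
We therefore assume throughout that $n$ is large and $L^{-1/2} \le \delta \le 1/20$.

A {\em batch of size $s$} consists of $\Poi(s)$ fresh samples from $p$.
The number of times that $u$ occurs is its {\em count}.
The counts in a batch are independent, and the count of $u$ has distribution $\Poi(s\lambda_u/n)$.
Our testers abort if they draw more than twice the total size of all their batches, which happens with probability $o(1)$.

\subsection{Reducing Monotonicity to Layers}

The first lemma says that it suffices to control each threshold $\theta_j$ separately.

\begin{lemma}[Repairing Layer by Layer]
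\label{lem:layers}
    For each $j \ge 1$, let $C_j \subseteq V$ contain $u$ or $v$ whenever $u \preceq v$, $\lambda_u \ge \theta_{j+1}$, and $\lambda_v \le \theta_{j-1}$.
    Then $p$ is within total variation distance $5\delta + \frac{\delta}{n}\sum_{j \ge 1} \theta_j |C_j|$ of a monotone distribution.
\end{lemma}

With Section~\ref{sec:general} in mind, we allow the two ends of an edge to have different thresholds.
We also allow a set of vertices that are required outright to be above their threshold.

\begin{definition}[Layers]
    A {\em layer} consists of a directed graph $G \subseteq V \times V$ (loops are allowed), a set $W_0 \subseteq V$, thresholds $\theta, \theta' \in [\delta, 3T]$, and a tolerance $\gamma \in [L^{-9}, 1/2]$.
    A vertex $u$ is {\em high} if $\lambda_u \ge (1+\delta)\theta$, and {\em low} if $\lambda_u \le \theta'/(1+\delta)$.
    \begin{itemize}
        \item The pair $(G, W_0)$ is {\em consistent} if $\lambda_v > \theta'$ for every $v \in W_0$, and for every $v$ that has an edge $(u,v) \in G$ with $\lambda_u > \theta$.
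        \item A {\em cover} of $(G, W_0)$ is a set that contains every low vertex of $W_0$, and an endpoint of every edge $(u,v) \in G$ with $u$ high and $v$ low.
    \end{itemize}
\end{definition}

Our aim is to accept consistent layers, and to reject layers that have no cover of size $O(\gamma n)$.

\subsection{Reducing General Graphs to Low-Degree Graphs}

Fix a layer, and set
\[
    m = \left\lceil \frac{2}{\delta} \ln\frac{400}{\gamma^3} \right\rceil, \qquad
    \rho = \Pr\left[\Poi(\theta/L^{11}) \ge m\right], \qquad
    D = \left\lceil \frac{12 L}{\rho} \right\rceil.
\]
In a batch of size $n/L^{11}$, a vertex with $\lambda_u \le \theta$ occurs at least $m$ times with probability at most $\rho$.
A high vertex does so with a much larger probability.
Algorithm~\ref{alg:sparsify} uses this difference to examine groups of $D$ vertices.
It maintains a set $A$ of vertices that may still be high, a set $B$ of vertices that may still be low, and a set $W$ of vertices that should not be low.

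\begin{algorithm}[t]
\SetAlgoNoLine
\KwIn{A layer $(G, W_0, \theta, \theta', \gamma)$.}
\KwOut{A graph $H \subseteq G$ and a set $W \supseteq W_0$.}
$A \leftarrow V$, $B \leftarrow V \setminus W_0$, $W \leftarrow W_0$\;
\While{true}{
    Start a new round with no stars, and go through $B$ in any order. If $v$ has at least $D$ in-neighbors in $A$ that are each a leaf of fewer than $D$ stars so far, form a star with center $v$ and $D$ of them as leaves\;
    \lIf{there are at most $\gamma n$ stars}{exit the loop}
    Draw a batch of size $n/L^{11}$. Call a star {\em hot} if at least $2\rho D$ of its leaves have count at least $m$, and {\em cold} otherwise\;
    Move the centers of hot stars from $B$ to $W$\;
    Delete from $A$ every vertex that is a leaf of at least $\gamma D/4$ cold stars\; \label{line:cold}
}
Delete from $B$ the centers of the stars of the last round, and from $A$ every vertex that is a leaf of $D$ of these stars\; \label{line:last}
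Delete from $A$ every vertex with more than $D/\gamma$ out-neighbors in $B$\; \label{line:degree}
\Return $H = G \cap (A \times B)$ and $W$\;
\caption{Reducing the degree of a layer.}
\label{alg:sparsify}
\end{algorithm}

\begin{lemma}[Degree Reduction]
\label{lem:sparsify}
    We have $\ln D = O(\ell \ln(1/\gamma)/\delta)$, and in particular $D = n^{o(1)}$.
    Algorithm~\ref{alg:sparsify} draws at most $8/\gamma$ batches.
    In $H$, all in-degrees are less than $D$, all out-degrees are at most $D/\gamma$, and no edge enters $W$.
    Moreover, with probability at least $1 - n^{-2}$, both of the following hold.
    \begin{itemize}
        \item If $(G, W_0)$ is consistent, then so is $(H, W)$.
        \item There is a set $X$ with $|X| \le 4\gamma n$ such that $C \cup X$ is a cover of $(G, W_0)$ whenever $C$ is a cover of $(H, W)$.
    \end{itemize}
\end{lemma}

\subsection{Testing a Single Layer}

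We would now like to count the low vertices in $W$ and the edges of $H$ from high to low vertices.
A single count says almost nothing about whether a vertex is low.
However, there is a function of the count whose {\em expectation} is nearly the right indicator.
Its values are large, but we will add up enough of them for the sum to concentrate.

\begin{lemma}[Estimating a Threshold with Small Bias]
\label{lem:soft}
    Let $\alpha > 0$, $0 < \eta < 1/2$, and $\Lambda = \ln\frac{128}{\delta^2\eta}$.
    There is a function $\psi_{\alpha,\eta}: \mathbb{N} \to \mathbb{R}$ with
    \[
        |\psi_{\alpha,\eta}| \le \frac{64\Lambda}{\delta^2} \exp\left(\frac{36\Lambda^2}{\delta^2\alpha}\right)
    \]
    such that $b(x) = \E[\psi_{\alpha,\eta}(\Poi(x))]$ lies in $[-\eta, 1+\eta]$ for all $x \ge 0$, is within $\eta$ of $1$ for $x \le \alpha$, and is within $\eta$ of $0$ for $x \ge (1+\delta)\alpha$.
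\end{lemma}

\begin{algorithm}[t]
\SetAlgoNoLine
\KwIn{A layer $(G, W_0, \theta, \theta', \gamma)$ and a batch size $s$.}
\KwOut{Accept or reject.}
Run Algorithm~\ref{alg:sparsify} to obtain $H$ and $W$\;
Let $\eta \leftarrow \gamma/(8D)$, $\alpha \leftarrow s\theta/n$, and $\alpha' \leftarrow s\theta'/((1+\delta)n)$\;
Draw two batches of size $s$, with counts $(N_u)_{u \in V}$ and $(N'_v)_{v \in V}$\;
$\displaystyle Z \leftarrow \sum_{v \in W} \psi_{\alpha',\eta}(N'_v) + \sum_{(u,v) \in H} \bigl(1 - \psi_{\alpha,\eta}(N_u)\bigr)\, \psi_{\alpha',\eta}(N'_v)$\;
Accept if $Z \le \gamma n/2$, and reject otherwise\;
\caption{Testing a layer.}
\label{alg:layer}
\end{algorithm}

Algorithm~\ref{alg:layer} combines the degree reduction with these estimators.

\begin{lemma}[Correctness of the Layer Test]
\label{lem:layer}
    There is an absolute constant $K$ with the following property.
    Suppose
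    \[
        s \ge K \cdot \frac{n\ell^2}{L} \cdot \frac{\ln^2(1/\gamma)}{\delta^4 \min(\theta,\theta')}.
    \]
    Then, with probability at least $1 - 2n^{-2}$, Algorithm~\ref{alg:layer} accepts if $(G, W_0)$ is consistent, and accepts only if $(G, W_0)$ has a cover of size at most $6\gamma n$.
\end{lemma}

\subsection{Testing All Layers}

Thresholds above $T$ are easy, because values of that size can be estimated individually.
Draw a batch of size $n/L$, let $\widehat\lambda_u$ be $L$ times the count of $u$, and define
\[
    I_u = \left\{ t \ge 0 \;\middle|\; |\widehat\lambda_u - t| \le \tfrac{\delta}{10} \max(t, T) \right\}.
\]

\begin{lemma}[Confidence Intervals]
\label{lem:intervals}
    Each $I_u$ is a nonempty compact interval, and any $t \le t'$ in $I_u$ satisfy $t' - t \le \frac{\delta}{5}\max(t', T)$.
    With probability at least $1 - n^{-2}$, we have $\lambda_u \in I_u$ for all $u$.
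\end{lemma}

Algorithm~\ref{alg:main} tests the remaining thresholds with Algorithm~\ref{alg:layer}.
Higher layers carry more weight in Lemma~\ref{lem:layers}, so they get a smaller tolerance.
This is affordable because the sample size in Lemma~\ref{lem:layer} depends only logarithmically on the tolerance, and is inversely proportional to the threshold.

\begin{algorithm}[t]
\SetAlgoNoLine
\KwIn{A partial order $\preceq$ on $V$, a distance $\varepsilon$, and sample access to $p$.}
\KwOut{Accept or reject.}
Compute the intervals $I_u$, and reject if $\min I_u > \max I_v$ for some $u \preceq v$\; \label{line:heavy}
Let $G \leftarrow \{(u,v) \mid u \preceq v\}$ and $s \leftarrow 10K n\ell^2 \ln^2(1/\delta)/(\delta^5 L)$\;
\For{each $j \ge 1$ with $\theta_j \le T$}{
    Let $\gamma_j \leftarrow \delta/(1+\theta_j)^2$\;
    Run Algorithm~\ref{alg:layer} on $(G, \emptyset, \theta_j, \theta_j, \gamma_j)$ and $s$, using the same batches for all $j$\;
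}
Accept if all runs accept, and reject otherwise\;
\caption{Testing monotonicity over a partial order.}
\label{alg:main}
\end{algorithm}

\begin{theorem}[Sublinear Testing over Every Partial Order]
\label{thm:main}
    For every partial order on $n \ge 16$ elements and every $\varepsilon \in (0,1)$, monotonicity of a distribution can be tested at distance $\varepsilon$ with
    \[
        O\left(\frac{n(\log\log n)^2}{\log n} \cdot \frac{\log^2(2/\varepsilon)}{\varepsilon^5}\right)
    \]
    samples, in time polynomial in $n$ and $1/\varepsilon$.
\end{theorem}

\section{Generalizing to Two-Variable Constraints}
\label{sec:general}

So far, every constraint has compared two probabilities directly.
We now let a lower bound on one probability imply a different lower bound on another.

\begin{definition}[Monotone Two-Variable Systems]
    A {\em monotone two-variable system} is a finite list of inequalities $a\,p(u) - b\,p(v) \le c$, where $u, v \in V$, the coefficients are rational, and $a, b \ge 0$.
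    We assume that at least one distribution satisfies the system.
\end{definition}

Such systems express Lipschitz conditions $|p(u) - p(v)| \le c_{uv}$ and ratio bounds $p(u) \le c_{uv}\, p(v)$ on any graph.
They also express monotonicity of the likelihood ratio with respect to a known distribution, and arbitrary upper and lower bounds on single probabilities.

\paragraph{Edges between layers.}
Let $Q$ be the set of $x \in \mathbb{R}_+^V$ such that $x/n$ satisfies the system.
Like the set of truthful mechanisms in \citet{zcc21}, $Q$ is closed under coordinatewise minimum $\wedge$ and maximum $\vee$.
So is
\[
    Q' = \{x \in Q \mid x_u \in I_u \text{ for all } u \in V\}.
\]
Let $J$ be the least index with $\theta_{J-1} \ge 2T$.
For $1 \le i, j \le J$, define
\begin{align*}
    G_{ij} &= \{(u,v) \mid \text{no } x \in Q' \text{ has } x_u > \theta_i \text{ and } x_v \le \theta_j\}, \\
    W_j &= \{v \mid \text{no } x \in Q' \text{ has } x_v \le \theta_j\}.
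\end{align*}

\paragraph{The tester.}
The tester computes the intervals $I_u$, and rejects if $Q'$ is empty.
Otherwise, it runs Algorithm~\ref{alg:layer} on every layer $(G_{ij}, W_j, \theta_i, \theta_j, \gamma)$, with
\[
    \gamma = \frac{\delta}{12 J^2 T} \qquad \text{and} \qquad s = K \cdot \frac{n\ell^2 \ln^2(1/\gamma)}{\delta^5 L},
\]
using the same batches for all layers.
It accepts if all runs accept.

\begin{theorem}[Sublinear Testing of Two-Variable Systems]
\label{thm:general}
    For every monotone two-variable system on $n \ge 16$ elements and every $\varepsilon \in (0,1)$, there is a tester that accepts distributions satisfying the system and rejects distributions at total variation distance at least $\varepsilon$ from all of those, each with probability at least $2/3$.
    It uses
    \[
        O\left(\frac{n (\log\log n)^4}{\varepsilon^5 \log n}\right)
    \]
    samples, and time polynomial in $n$, $1/\varepsilon$, and the size of the system.
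\end{theorem}

The proof is in Appendix~\ref{app:general}.
Monotonicity over a matching is a special case, so the lower bound $\Omega(n/\log n)$ applies here too.

\appendix

\section{Omitted Proofs in Section~\ref{sec:monotone}}
\label{app:monotone}

We use three standard facts.
\begin{itemize}
    \item {\em Chernoff bounds.} Let $Y$ be Poisson or a sum of independent indicators, with mean $\mu$.
    If $\mu \le \mu'$ and $0 < \kappa \le 1$, then $\Pr[|Y - \mu| \ge \kappa\mu'] \le 2e^{-\kappa^2\mu'/3}$.
    If $\mu \ge \mu'$, then $\Pr[Y \le \mu'/2] \le e^{-\mu'/8}$.
    \item {\em Bounded differences} \citep{mcdiarmid89}. Let $Z$ be a function of $k$ independent variables, each of which can change it by at most $c$.
    Then $\Pr[|Z - \E Z| \ge t] \le 2e^{-2t^2/(kc^2)}$.
    \item {\em Laguerre polynomials} \citep[Section~7.21]{szego75}. The polynomial $\Lag_k(t) = \sum_{i=0}^k \binom{k}{i}(-t)^i/i!$ satisfies $|\Lag_k(t)| \le e^{t/2}$ for all $k \ge 0$ and $t \ge 0$.
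\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
    For $j \ge 1$, define
    \[
        U_j = \{v \mid u \preceq v \text{ for some } u \notin C_j \text{ with } \lambda_u \ge \theta_{j+1}\}.
    \]
    Each $U_j$ is closed upward, and $U_j$ is empty for large $j$.
    Let $w_j = \theta_{j+1} - \theta_j = \delta\theta_j$.
    Then $q = \sum_{j \ge 1} w_j \mathbf{1}_{U_j}$ is nonnegative and monotone.

    Consider a vertex $v \notin C_j$.
    If $\lambda_v \ge \theta_{j+1}$, then $v \in U_j$.
    If $v \in U_j$, then $\lambda_v > \theta_{j-1}$, by the assumption on $C_j$.
    Writing $e_v = \sum_{j: v \in C_j} w_j$, we obtain, for every vertex $v$,
    \[
        \sum_{j \ge 1:\, \theta_{j+1} \le \lambda_v} w_j - e_v \;\le\; q_v \;\le\; \sum_{j \ge 1:\, \theta_{j-1} < \lambda_v} w_j + e_v.
    \]
    Both sums telescope.
    The first is at least $\lambda_v/(1+\delta) - \theta_1$, and the second is at most $(1+\delta)^2\lambda_v$.
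    Hence $|q_v - \lambda_v| \le 3\delta\lambda_v + 2\delta + e_v$.
    Summing over $v$ gives $\|q/n - p\|_1 \le d$, where $d$ is the bound in the statement.

    If $q = 0$, then $d \ge 1$ and the claim is trivial.
    Otherwise, $q/\|q\|_1$ is a monotone distribution whose $\ell_1$ distance from $q/n$ is $|1 - \|q\|_1/n| \le d$.
    Its $\ell_1$ distance from $p$ is thus at most $2d$, and its total variation distance is at most $d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparsify}]
    First consider the size of $D$.
    Let $x = \theta/L^{11}$, so that $L^{-12} \le x \le 1$.
    We have $m = O(\ln(1/\gamma)/\delta) = O(\ell\sqrt{L})$, so $m \le L$.
    Therefore
    \[
        \rho \ge e^{-x} x^m/m! \ge e^{-1} L^{-13m},
    \]
    and $\ln D = O(m\ell)$.
    This is the claimed bound, and it is $o(L)$.

    Next we bound the number of batches.
    A round that draws a batch has more than $\gamma n$ stars, with distinct centers.
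    If at least half of them are hot, then $B$ loses more than $\gamma n/2$ vertices.
    Otherwise, the cold stars have more than $\gamma nD/2$ leaves, counted with multiplicity.
    Vertices that are leaves of fewer than $\gamma D/4$ cold stars account for less than $\gamma nD/4$ of this total, and each other vertex accounts for at most $D$.
    So $A$ loses more than $\gamma n/4$ vertices in Line~\ref{line:cold}.
    Since $|A| + |B| \le 2n$ initially, there are at most $8/\gamma$ such rounds.

    Now consider the degrees.
    The last round has at most $\gamma n$ stars, so at most $\gamma n$ vertices are leaves of $D$ of them.
    Line~\ref{line:last} thus deletes at most $2\gamma n$ vertices.
    A vertex that remains in $B$ did not become a center in that round.
    Every vertex that remains in $A$ was available as a leaf throughout the round.
    Hence each remaining vertex of $B$ has fewer than $D$ in-neighbors in $A$.
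    There are then fewer than $nD$ edges from $A$ to $B$, so Line~\ref{line:degree} deletes at most $\gamma n$ vertices.
    The degree bounds follow.
    No edge of $H$ enters $W$, because $B$ and $W$ are always disjoint.

    We turn to the probabilistic claims.
    Fix a star, and condition on all earlier batches.
    Let $Y$ be the number of its leaves with count at least $m$.
    This is a sum of $D$ independent indicators.
    We say that the star is {\em misjudged} if one of the following two events occurs.
    \begin{itemize}
        \item All its leaves have $\lambda_u \le \theta$, and it is hot.
        For such a star, $\E Y \le \rho D$, so $\Pr[Y \ge 2\rho D] \le 2e^{-\rho D/3} \le 2n^{-4}$.
        \item More than $\gamma^3 D/32$ of its leaves are high, and it is cold.
        For every $k$,
        \[
            \Pr[\Poi((1+\delta)x) = k] = e^{-\delta x}(1+\delta)^k \Pr[\Poi(x) = k].
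        \]
        So a high leaf has count at least $m$ with probability at least $(1+\delta)^m\rho/e$.
        Since $\ln(1+\delta) \ge \delta/2$, this is at least $400\rho/(e\gamma^3)$.
        For such a star, $\E Y \ge 4\rho D$, so $\Pr[Y < 2\rho D] \le e^{-\rho D/2} \le n^{-6}$.
    \end{itemize}
    At most $8n/\gamma \le 8nL^9$ stars are judged in total.
    With probability at least $1 - n^{-2}$, none is misjudged, and we assume this from now on.

    Suppose $(G, W_0)$ is consistent.
    A vertex $v$ that moves to $W$ is the center of a hot star, so it has an in-neighbor with $\lambda_u > \theta$.
    Hence $\lambda_v > \theta'$.
    As $H \subseteq G$, the pair $(H, W)$ is consistent.

    Finally, in each round the cold stars have at most $n\gamma^3 D/32$ high leaves, counted with multiplicity.
    So Line~\ref{line:cold} deletes at most
    \[
        \frac{n\gamma^3 D/32}{\gamma D/4} = \frac{\gamma^2 n}{8}
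    \]
    high vertices per round, and at most $\gamma n$ overall.
    Let $X$ consist of these high vertices and the vertices deleted in Lines~\ref{line:last} and~\ref{line:degree}.
    Then $|X| \le 4\gamma n$.

    Let $C$ be a cover of $(H, W)$.
    It contains every low vertex of $W_0 \subseteq W$.
    Take an edge $(u,v) \in G$ with $u$ high, $v$ low, and $u, v \notin X$.
    Then $u$ stays in $A$ until the end.
    Either $v \in W$, in which case $v \in C$, or $v$ stays in $B$, in which case $(u,v) \in H$ and $C$ contains one of its endpoints.
    So $C \cup X$ is a cover of $(G, W_0)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
    The plan is to view $\sqrt{x}$ as the length of a vector in the plane.
    We smooth the indicator of a disk, discard its high frequencies, and estimate each remaining frequency without bias.

    Let $\beta = (1+\delta)\alpha$, $r = (\sqrt\beta + \sqrt\alpha)/2$, and $g = (\sqrt\beta - \sqrt\alpha)/2$.
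    Since $\sqrt{1+\delta} - 1 = \delta/(\sqrt{1+\delta}+1)$, we have $r/g \le 8/\delta$ and $g \ge \delta\sqrt\alpha/6$.
    Set
    \[
        \sigma^2 = \frac{g^2}{2\Lambda}, \qquad R^2 = \frac{8\Lambda^2}{g^2}.
    \]
    For $z \in \mathbb{R}^2$, let $f(z) = \Pr[|z + \sigma\zeta| \le r]$, where $\zeta$ is a standard Gaussian vector in $\mathbb{R}^2$.
    We have $0 \le f \le 1$ and
    \[
        \Pr[\sigma|\zeta| \ge g] = e^{-g^2/(2\sigma^2)} = e^{-\Lambda} \le \eta/2.
    \]
    So $f(z) \ge 1 - \eta/2$ if $|z|^2 \le \alpha$, and $f(z) \le \eta/2$ if $|z|^2 \ge \beta$.

    The function $f$ is the convolution of a Gaussian density with the indicator of a disk of area $\pi r^2$.
    By Fourier inversion, $f(z) = \int_{\mathbb{R}^2} h(\xi) e^{i\langle \xi, z\rangle}\, d\xi$, where $h$ is real and radial and satisfies $|h(\xi)| \le \frac{r^2}{4\pi} e^{-\sigma^2|\xi|^2/2}$.
    For every $y \ge 0$, it follows that
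    \begin{equation}
    \label{eq:tail}
        \int_{|\xi| \ge y} |h(\xi)|\, d\xi \le \frac{r^2}{2\sigma^2} e^{-\sigma^2y^2/2} \le \frac{64\Lambda}{\delta^2} e^{-\sigma^2y^2/2}.
    \end{equation}
    For $y = R$, the right-hand side is $64\Lambda e^{-2\Lambda}/\delta^2 \le 64 e^{-\Lambda}/\delta^2 = \eta/2$.

    Now define
    \[
        \psi_{\alpha,\eta}(k) = \int_{|\xi| \le R} h(\xi)\, \Lag_k(|\xi|^2/4)\, d\xi.
    \]
    By \eqref{eq:tail} with $y = 0$ and the bound on Laguerre polynomials, $|\psi_{\alpha,\eta}| \le (64\Lambda/\delta^2)\, e^{R^2/8}$.
    Since $R^2/8 = \Lambda^2/g^2 \le 36\Lambda^2/(\delta^2\alpha)$, this is the claimed bound.

    Let $N \sim \Poi(x)$, so that $\E\binom{N}{k} = x^k/k!$.
    Then, by absolute convergence,
    \[
        \E\bigl[\Lag_N(|\xi|^2/4)\bigr] = \sum_{k \ge 0} \frac{(-x|\xi|^2/4)^k}{(k!)^2} = \frac{1}{2\pi}\int_0^{2\pi} e^{i|\xi|\sqrt{x}\cos\phi}\, d\phi.
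    \]
    (The last two expressions are the series and the integral for the Bessel function $J_0(|\xi|\sqrt{x})$.)
    Because $h$ is radial, any $z$ with $|z|^2 = x$ satisfies
    \[
        b(x) = \int_{|\xi| \le R} h(\xi) e^{i\langle\xi, z\rangle}\, d\xi.
    \]
    By \eqref{eq:tail}, $|b(x) - f(z)| \le \eta/2$.
    The three properties of $b$ now follow from those of $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
    Condition on an output $(H, W)$ for which the conclusions of Lemma~\ref{lem:sparsify} hold.
    We first show that $Z$ is concentrated.
    With $\eta = \gamma/(8D)$, the parameter of Lemma~\ref{lem:soft} is $\Lambda = O(\ell\ln(1/\gamma)/\delta)$.
    Both $\alpha$ and $\alpha'$ are at least $s\min(\theta,\theta')/(2n)$.
    So the exponent in that lemma is, for both estimators,
    \[
        O\left(\frac{\ell^2\ln^2(1/\gamma)}{\delta^4} \cdot \frac{n}{s\min(\theta,\theta')}\right) = O(L/K).
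    \]
    Choose $K$ so that this is at most $L/20$.
    Then every term of $Z$ has absolute value at most $n^{1/10+o(1)}$.
    Each of the $2n$ independent counts appears in at most $D/\gamma = n^{o(1)}$ terms.
    By the bounded differences inequality,
    \[
        \Pr\bigl[|Z - \E Z| \ge \gamma n/8\bigr] \le \exp\bigl(-n^{4/5-o(1)}\bigr) \le n^{-2}.
    \]
    From now on, we assume only that $|Z - \E Z| \le \gamma n/4$, which leaves room for rounding errors.

    Let $a_u = 1 - \E[\psi_{\alpha,\eta}(N_u)]$ and $b_v = \E[\psi_{\alpha',\eta}(N'_v)]$.
    By Lemma~\ref{lem:soft}, these numbers lie in $[-\eta, 1+\eta]$.
    Moreover:
    \begin{itemize}
        \item $|a_u| \le \eta$ if $\lambda_u \le \theta$, and $a_u \ge 1-\eta$ if $u$ is high;
        \item $|b_v| \le \eta$ if $\lambda_v \ge \theta'$, and $b_v \ge 1-\eta$ if $v$ is low.
    \end{itemize}
    The two batches are independent, so
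    \[
        \E Z = \sum_{v \in W} b_v + \sum_{(u,v) \in H} a_u b_v.
    \]
    By Lemma~\ref{lem:sparsify}, there are at most $nD$ terms in total.

    Suppose $(G, W_0)$ is consistent.
    Then so is $(H, W)$, and every term has absolute value at most $\eta(1+\eta) \le 2\eta$.
    Hence $\E Z \le 2\eta nD = \gamma n/4$ and $Z \le \gamma n/2$, so the algorithm accepts.

    Conversely, suppose the algorithm accepts, so that $\E Z \le 3\gamma n/4$.
    Let $k$ be the number of low vertices in $W$ plus the number of edges of $H$ from a high vertex to a low vertex.
    Each of the corresponding terms is at least $(1-\eta)^2 \ge 1/2$, and every other term is at least $-2\eta$.
    So $\E Z \ge k/2 - \gamma n/4$, which gives $k \le 2\gamma n$.
    Taking one vertex for each of these $k$ terms gives a cover of $(H, W)$.
    Adding the set $X$ of Lemma~\ref{lem:sparsify} gives a cover of $(G, W_0)$ of size at most $6\gamma n$.
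\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:intervals}]
    The two functions $t \pm \frac{\delta}{10}\max(t,T)$ are continuous, increasing, and unbounded.
    So $I_u$ is a compact interval, and it contains $\widehat\lambda_u$.
    The bound on $t' - t$ follows from the triangle inequality.
    For the last claim, apply the Chernoff bound to the count of $u$, with $\mu' = \max(\lambda_u, T)/L \ge L^3$ and $\kappa = \delta/10$.
    It gives $\Pr[\lambda_u \notin I_u] \le 2e^{-L^2/300} \le n^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Outside the range of parameters assumed in Section~\ref{sec:monotone}, we learn $p$ to within $\varepsilon/3$ and compute the distance of the estimate to monotonicity by linear programming.
    Within that range, we use Algorithm~\ref{alg:main}.

    First we check that Lemma~\ref{lem:layer} applies.
    For $\theta_j \le T$, we have $L^{-9} \le \gamma_j \le 1/2$.
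    Since $\ln(1+t) \le \sqrt{t}$ and $\theta_j \ge \delta$,
    \[
        \frac{\ln^2(1/\gamma_j)}{\theta_j} \le \frac{\bigl(\ln(1/\delta) + 2\sqrt{\theta_j}\bigr)^2}{\theta_j} \le \frac{2\ln^2(1/\delta)}{\delta} + 8 \le \frac{10\ln^2(1/\delta)}{\delta}.
    \]
    So $s$ is large enough for every layer.
    There are $O(\ell/\delta) \le L$ layers.
    By a union bound, which does not need the runs to be independent, the conclusions of Lemma~\ref{lem:intervals} and of Lemma~\ref{lem:layer} for all layers hold with probability $1 - o(1)$.
    We assume that they do.

    If $p$ is monotone, then Line~\ref{line:heavy} does not reject, because $\lambda_u \in I_u$ for all $u$.
    Every layer is consistent, so the algorithm accepts.

    Now suppose the algorithm accepts.
    For $\theta_j \le T$, let $C_j$ be a cover of layer $j$ of size at most $6\gamma_j n$.
    This set satisfies the condition of Lemma~\ref{lem:layers}.

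    For $\theta_j > T$, we claim that $C_j = \emptyset$ satisfies it.
    Otherwise, there are $u \preceq v$ with $\lambda_u \ge \theta_{j+1}$ and $\lambda_v \le \theta_{j-1}$.
    By Lemma~\ref{lem:intervals}, every $t \in I_u$ has $t \ge (1-\delta/5)\lambda_u > \theta_j$.
    Every $t' \in I_v$ has $t' \le \theta_j$, since $t' > \theta_j$ would imply $\lambda_v \ge (1-\delta/5)t' > \theta_{j-1}$.
    So Line~\ref{line:heavy} would have rejected, a contradiction.

    Using $\delta\theta_j = (1+\delta)(\theta_j - \theta_{j-1})$, we have
    \[
        \sum_{j \ge 1} \theta_j\gamma_j = (1+\delta)\sum_{j \ge 1} \frac{\theta_j - \theta_{j-1}}{(1+\theta_j)^2} \le (1+\delta)\int_0^\infty \frac{dt}{(1+t)^2} \le 2.
    \]
    By Lemma~\ref{lem:layers}, $p$ is within distance $5\delta + 12\delta < \varepsilon$ of a monotone distribution.
    This proves correctness.

    The algorithm uses one batch of size $n/L$, at most $8L^9$ batches of size $n/L^{11}$, and two batches of size $s$.
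    Their total size is $O(s)$, as claimed.

    For the running time, the only step that needs comment is the evaluation of the estimators.
    Additive accuracy $n^{-2}$ changes $Z$ by $o(1)$, which is within the slack left in the proof of Lemma~\ref{lem:layer}.
    Each value is an integral over a disk of radius $O(\sqrt{L})$, and the integrand and its gradient are bounded by a polynomial in $n$.
    So numerical integration reaches this accuracy in polynomial time.
\end{proof}

\section{Omitted Proofs in Section~\ref{sec:general}}
\label{app:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
    As before, we use learning outside the assumed range of parameters.

    We first verify that $Q$ is closed under $\vee$ and $\wedge$.
    Let $x, y \in Q$, and consider an inequality $a x_u - b x_v \le cn$.
    Its left-hand side at $x \vee y$ is at most its value at whichever of $x, y$ is larger in coordinate $u$.
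    Its left-hand side at $x \wedge y$ is at most its value at whichever is smaller in coordinate $v$.
    So both vectors lie in $Q$.
    Intersecting with a product of intervals preserves this property, and both $Q$ and $Q'$ are convex.

    We have $J = O(\ell/\delta) \le L$ and $\theta_J \le 2(1+\delta)^2 T \le 3T$.
    Hence $\gamma \ge L^{-9}$, and Lemma~\ref{lem:layer} applies to all $J^2$ layers.
    Since $\ln(1/\gamma) = O(\ell)$, the number of samples is as claimed.
    The sets $G_{ij}$ and $W_j$ can be computed by linear programming, and they depend only on the batch used for the intervals.
    So, with probability $1 - o(1)$, the conclusions of Lemma~\ref{lem:intervals} and of Lemma~\ref{lem:layer} for all layers hold.
    We assume that they do.

    If $p$ satisfies the system, then $\lambda \in Q'$.
    By the definitions of $G_{ij}$ and $W_j$, every layer is consistent, and the tester accepts.

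    Now suppose the tester accepts.
    We construct $x \in Q'$ close to $\lambda$, and then correct its total mass.
    Let $C$ be the union of the covers given by Lemma~\ref{lem:layer}, so that
    \[
        |C| \le 6\gamma nJ^2 = \frac{\delta n}{2T}.
    \]
    Call a vertex $u$ {\em light} if $\max I_u \le 2T$.
    Let $S$ be the set of light vertices outside $C$, and let $S^+ = \{u \in S \mid \lambda_u \ge \theta_2\}$.
    For $v \in S$, let $j(v)$ be the least $j \ge 1$ with $\lambda_v \le \theta_{j-1}$.
    For $u \in S^+$, let $i(u)$ be the largest $i$ with $\theta_{i+1} \le \lambda_u$.
    All these indices lie between $1$ and $J$.

    Since $C$ covers every layer and is disjoint from $S$, we have the following.
    \begin{itemize}
        \item For $v \in S$, we have $v \notin W_{j(v)}$. So some $y^v \in Q'$ has $y^v_v \le \theta_{j(v)}$.
        \item For $u \in S^+$ and $v \in S$, we have $(u,v) \notin G_{i(u)j(v)}$. So some $y^{uv} \in Q'$ has $y^{uv}_u > \theta_{i(u)}$ and $y^{uv}_v \le \theta_{j(v)}$.
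    \end{itemize}
    We combine these vectors by the standard interpolation formula for lattices \citep[cf.][]{bp75}:
    \[
        x = \left(\bigwedge_{v \in S} y^v\right) \vee \bigvee_{u \in S^+} \left(\bigwedge_{v \in S} y^{uv}\right) \in Q'.
    \]
    If $S$ is empty, we take any $x \in Q'$ instead.
    By construction, $x_v \le \theta_{j(v)}$ for all $v \in S$, and $x_u > \theta_{i(u)}$ for all $u \in S^+$.

    We bound $|x_u - \lambda_u|$ in three cases.
    \begin{itemize}
        \item $u \in S$.
        Then $x_u \le \max(\theta_1, (1+\delta)^2\lambda_u)$.
        Also, either $x_u \ge \lambda_u/(1+\delta)^2$ or $\lambda_u < \theta_2$.
        Since $\theta_1 < \theta_2 \le 2\delta$, we get $|x_u - \lambda_u| \le 3\delta\lambda_u + 2\delta$.
        \item $u$ is light and $u \in C$.
        Both values lie in $[0, 2T]$, so these vertices contribute at most $2T|C| \le \delta n$ in total.
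        \item $u$ is not light.
        Let $t' = \max I_u > 2T$.
        By Lemma~\ref{lem:intervals}, both values lie in $[(1-\delta/5)t', t']$, so $|x_u - \lambda_u| \le \delta\lambda_u$.
    \end{itemize}
    Altogether, $\|x - \lambda\|_1 \le 6\delta n$.

    Finally, since some distribution satisfies the system, there is $z \in Q$ with $\|z\|_1 = n$.
    Suppose $\|x\|_1 \le n$.
    The segment from $x$ to $x \vee z$ lies in $Q$, no coordinate decreases along it, and its endpoint has mass at least $n$.
    So it contains a point $x'$ of mass $n$, and $\|x' - x\|_1 = n - \|x\|_1 \le 6\delta n$.
    If $\|x\|_1 > n$, the same argument applies to the segment from $x$ to $x \wedge z$.
    In both cases, $x'/n$ is a distribution that satisfies the system, and its total variation distance from $p$ is at most $6\delta < \varepsilon$.
\end{proof}

\end{document}
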